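\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Minimal solutions of periodic variational problems in $\R^2$:\\ an answer to a question of Bangert}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bangert asked whether a minimal solution of a periodic variational problem on $\R^n$ has no self-intersections as soon as its graph stays at bounded distance from a hyperplane. We prove that this is true for $n=2$, for every smooth integrand of Moser type and every slope. For $n\ge3$ we prove it for all slopes with at most one resonance.

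As a consequence, every minimizer of an Allen-Cahn energy in a periodic planar medium is a pure phase or a plane-like front.
\end{abstract}

\section{Introduction}

The theory of minimal solutions $u:\R^n\to\R$ of periodic energies
\[
E(u,\Omega)=\int_\Omega F(x,u,\nabla u)\,dx
\]
was founded by Moser \cite{Mo} and developed by Bangert \cite{B87,B89}; see \cite{RS} for later work. It is the PDE counterpart of Aubry-Mather theory and of the results of Morse and Hedlund on minimal geodesics \cite{Morse,Hed}. Almost all of it concerns solutions whose graphs have no self-intersections on the torus. We show that in the plane this hypothesis is equivalent to a growth condition.

We work under Moser's hypotheses. The integrand $F(x,z,p)$ is $C^\infty$ and $1$-periodic in $x_1,\dots,x_n,z$, and for some $\Lambda>0$,
\begin{equation}\label{moser}
\begin{gathered}
\Lambda^{-1}I\le F_{pp}\le\Lambda I,\qquad |F_{pz}|+|F_{px}|\le\Lambda(1+|p|),\\
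|F_{zz}|+|F_{zx}|+|F_{xx}|\le\Lambda(1+|p|^2).
\end{gathered}
\end{equation}
A function $u\in H^1_{\rm loc}(\R^n)$ is a \emph{minimal solution} if $E(u,\Omega)\le E(u+\zeta,\Omega)$ for all bounded open $\Omega$ and all $\zeta\in H^1_0(\Omega)$. For $\tau=(k,j)\in\Z^n\times\Z$ we set
\[
\tau u(x)=u(x+k)-j,\qquad T_ku(x)=u(x+k).
\]
Two functions are \emph{comparable} if their difference does not change sign. We say that $u$ has \emph{no self-intersections} if it is comparable with every $\tau u$. By the strong maximum principle, one then has $\tau u>u$, $\tau u<u$ or $\tau u\equiv u$.

Moser proved that a minimal solution without self-intersections satisfies
\begin{equation}\label{plane}
\sup_{\R^n}|u(x)-\alpha\cdot x|<\infty\quad\text{for some }\alpha\in\R^n.
\end{equation}
Harmonic polynomials show that minimality alone implies neither property. Bangert \cite[Section 8]{B89} asked about the converse of Moser's theorem: \emph{is every minimal solution satisfying \eqref{plane} free of self-intersections?} This is a periodic version of De Giorgi's conjecture for minimizers, as explained in \cite{JGV}.

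The difficulty depends on the rank $r(\alpha)$ of the group of resonances
\[
G_\alpha=\{(k,j)\in\Z^{n+1}:\ \alpha\cdot k=j\}.
\]
Bangert gave a positive answer when $r(\alpha)=0$. Farina and Valdinoci \cite{FV} treated the autonomous integrands $\frac12|p|^2+V(z)$, for $n\le3$, and for $\alpha\ne0$ in any dimension. In that setting the derivatives of $u$ solve the linearized equation, a tool which is lost when $F$ depends on $x$. For $n\ge8$ and $\alpha=0$ the answer is negative, because of the non-planar Allen-Cahn minimizers of \cite{LWW}. To our knowledge, for $x$-dependent integrands the question has remained open even when $n=2$. We settle this case.

\begin{thm}\label{main}
Let $n=2$. Every minimal solution satisfying \eqref{plane} has no self-intersections.
\end{thm}

Thus Bangert's classification \cite{B89} covers all planar minimal solutions satisfying \eqref{plane}. No genericity is assumed: the periodic minimizers may be degenerate, and they may form a Cantor set or a foliation. The first part of the proof works in any dimension.

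\begin{thm}\label{rankone}
Let $n\ge2$ and $r(\alpha)\le1$. Every minimal solution satisfying \eqref{plane} has no self-intersections.
\end{thm}

We do not treat the case where $n\ge3$ and $r(\alpha)\ge2$. Theorem \ref{main} also gives a planar converse to Valdinoci's existence theorem for plane-like minimizers \cite{V}.

\begin{cor}\label{AC}
Let $A(x)$ be symmetric positive definite and let $V(x,z)\ge0$, both smooth and $\Z^2$-periodic in $x$, with $V(x,\pm1)=0$ and $V>0$ for $|z|<1$. Let $u:\R^2\to[-1,1]$ be minimal for $\int\frac12A\nabla u\cdot\nabla u+V(x,u)$. Then either $u\equiv\pm1$, or there is a unit vector $\nu$ such that $u\to\pm1$ uniformly as $\nu\cdot x\to\pm\infty$ and $T_ku>u$ whenever $k\cdot\nu>0$.
\end{cor}

Our strategy comes from the work of Bronsard, Sandier and Sternberg \cite{BSS} on three-well Allen-Cahn systems with equality in the triangle inequality. There, two transitions whose costs add up repel each other, so holding them together near the origin wastes a fixed amount of energy. They detect this waste by comparing a lower bound, obtained by slicing into one-dimensional problems, with an upper bound whose error is $o(1)$ on circles selected by a cruder estimate. The same additivity holds here for transitions between successive periodic minimizers. For us the fixed waste comes from a crossing of $u$ with one of its translates, and the slices are obtained by sorting translates in increasing order.

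In Section 2 we estimate the energy gained from a crossing and the cost of exploiting it, and we prove Theorem \ref{rankone}. Section 3 contains stability estimates for periodic almost minimizers. In Section 4 a crude upper bound shows that, far from the origin, $u$ consists of almost flat interfaces. In Section 5 we prove by slicing that these have a common direction. This gives an $o(1)$ upper bound, and hence Theorem \ref{main}, in Section 6.

\section{Preliminaries and background}

We write $\vee$ and $\wedge$ for maximum and minimum, and $\Phi[f](x)=\Phi(x,f(x),\nabla f(x))$. We say that $f$ \emph{can be improved by $\Delta$ in $\Omega$} if $E(f+\zeta,\Omega)\le E(f,\Omega)-\Delta$ for some $\zeta\in H^1_0(\Omega)$.

We use the following standard facts \cite{GG,LU,Mo}. A function which minimizes $E$ on small balls is a smooth solution of the Euler-Lagrange equation. If it satisfies \eqref{plane}, its derivatives of positive order are bounded in terms of $F$, $\alpha$ and the supremum in \eqref{plane}. For bounded minimizers on a strip of width at least one, with smooth Dirichlet data, the gradient bound holds up to the boundary and does not depend on the width. Finally, $C^1_{\rm loc}$ limits of minimal solutions are minimal.

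Let $u_1,u_2$ be two such entire solutions with the same $\alpha$, and let $\varphi=u_1-u_2$. Averaging the Hessian of $F$ in $(z,p)$ along the segment from $(u_2,\nabla u_2)$ to $(u_1,\nabla u_1)$ gives a quadratic form
\[
q(f)=a\nabla f\cdot\nabla f+2f\,\beta\cdot\nabla f+c_0f^2 .
\]
Its coefficients are bounded in $C^1$, the matrix $a$ is uniformly elliptic, and
\begin{equation}\label{lin}
\LL\varphi:=\dv(a\nabla\varphi)+(\dv\beta-c_0)\varphi=0 .
\end{equation}
Hence $\varphi$ has the unique continuation property \cite{Ar}. If $\varphi\ge0$, then $|\nabla\varphi|\le C\varphi$ by Harnack's inequality. In general $\varphi_+$ is a subsolution, so it satisfies Caccioppoli's inequality and the local $L^1$-$L^\infty$ estimate \cite{GT}.

We will often \emph{sort} functions $f_1,\dots,f_N$, that is, replace them by their pointwise increasing rearrangement $w_1\le\dots\le w_N$. This preserves Lipschitz bounds. At almost every point the pairs $(w_i,\nabla w_i)$ are a permutation of the pairs $(f_i,\nabla f_i)$, so for every Borel function $\Phi$,
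\begin{equation}\label{sort}
\sum_i\Phi[w_i]=\sum_i\Phi[f_i]\quad\text{a.e.}
\end{equation}
If a translation permutes the $f_i$, it leaves each $w_i$ invariant.

The next two lemmas quantify the classical exchange argument of \cite{Morse,Mo,B89}.

\begin{lemma}\label{gain}
For $0<r\le1\le\rho$ there is $c>0$ with the following property. If $\varphi\le0$ on $B_r(x_0)$, then both $u_1\vee u_2$ and $u_1\wedge u_2$ can be improved in $B_{4\rho}(x_0)$ by $c\int_{B_\rho(x_0)}\varphi_+^2$.
\end{lemma}

\begin{proof}
Let $\psi=(16\rho^2-|x-x_0|^2)_+^m$. For large $m$ we have $\LL\psi\ge0$ outside $B_r(x_0)$ and $\LL\psi\ge c$ on $B_{2\rho}(x_0)\setminus B_r(x_0)$. Hence
\[
I:=\int\varphi_+\LL\psi\ge c\int_{B_{2\rho}(x_0)}\varphi_+\ge c\sup_{B_\rho(x_0)}\varphi_+ .
\]
Subtracting the equation for $u_2$, we see that the first variation of $E$ at $u_1\vee u_2=u_2+\varphi_+$ in the direction $\psi$ equals $-I$. So adding $t\psi$, with $0\le t\le1$, changes the energy by at most $-tI+Ct^2$. We take for $t$ a small multiple of $I$. For $u_1\wedge u_2=u_1-\varphi_+$ we subtract $t\psi$ instead.
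\end{proof}

\begin{lemma}\label{cost}
Assume that $u_1,u_2$ are minimal. Let $\xi$ have compact support, with $0\le\xi\le1$ and $|\nabla\xi|\le1$, and let $S$ be the unit neighborhood of $\{0<\xi<1\}$. If $u_1\vee u_2$ can be improved by $\Delta$ in an open set where $\xi=1$, then
\[
\Delta\le C\int|\nabla\xi|^2\varphi_+^2+C\Big(\sup_S\varphi_+\Big)^{1/2}\int_S\varphi_+^2 .
\]
In particular $\Delta\le C\int_S\varphi_+^2$.
\end{lemma}

\begin{proof}
We compare $u_1$ with $u_1-\xi\varphi_+$, and $u_2$ with the improvement of $u_2+\xi\varphi_+$. Let $U_i=(u_i,\nabla u_i)$, $X=U_1-U_2$ and $Y=(\xi\varphi_+,\nabla(\xi\varphi_+))$, and let $F'$ be the differential of $F$ in $(z,p)$. Minimality and the Euler-Lagrange equations give $\Delta\le\int_{\{\varphi>0\}}\Theta$, where
\[
\Theta=F(U_1-Y)-F(U_1)+F'(U_1)Y+F(U_2+Y)-F(U_2)-F'(U_2)Y .
\]
Almost everywhere on the part of $\{\varphi>0\}$ where $\xi\in\{0,1\}$ we have $Y=0$ or $Y=X$, and then $\Theta=q(\xi\varphi_+)$ exactly. On the remaining part $|Y|\le C|X|$, so $|\Theta-q(\xi\varphi_+)|\le C|X|^3$. Testing \eqref{lin} with $\xi^2\varphi_+$ gives
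\[
\int q(\xi\varphi_+)=\int(a\nabla\xi\cdot\nabla\xi)\,\varphi_+^2 .
\]
It remains to integrate $|X|^3$ over $\{\varphi>0\}\cap\{0<\xi<1\}$. Since $\varphi$ is bounded in $C^2$, it exceeds $\varphi(x)+c|\nabla\varphi(x)|^2$ somewhere in $B_1(x)$ if $\nabla\varphi(x)\neq0$. Hence $|X|\le C(\sup_S\varphi_+)^{1/2}$ on this set. By Caccioppoli's inequality, the integral of $|X|^2$ over it is at most $C\int_S\varphi_+^2$.
\end{proof}

In the rest of this section $u$ is a minimal solution satisfying \eqref{plane}. When $r(\alpha)=0$, the following statement is Bangert's theorem.

\begin{pro}\label{nonres}
If $\tau=(k,j)$ and $\omega:=\alpha\cdot k-j>0$, then $\tau u>u$.
\end{pro}

\begin{proof}
Let $\varphi=u-\tau u$. By \eqref{plane}, $\sum_{i=0}^{m-1}\varphi(x+ik)\le C-m\omega$. So for a fixed large $m$, one of these terms is at most $-\omega/2$. Hence there are $r,\rho$ such that every $x$ is within distance $\rho-1$ of the center of a ball of radius $r$ on which $\varphi<0$. By Lemma \ref{gain}, $u\vee\tau u$ can be improved in $B_{5\rho}(x)$ by $c\int_{B_1(x)}\varphi_+^2$.

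Let $I(R)=\int_{B_R}\varphi_+^2$. Cover $B_R$ by unit balls centered on a grid, and split the corresponding balls of radius $5\rho$ into a bounded number of disjoint families. One of these families gives an improvement by $cI(R)$ in $B_{R+6\rho}$. Lemma \ref{cost} then yields
\[
I(R)\le C\big(I(R+8\rho)-I(R)\big).
\]
Thus $I$ vanishes or grows exponentially. As $\varphi$ is bounded, $I\equiv0$. So $\varphi\le0$, and the inequality is strict because $\varphi\not\equiv0$.
\end{proof}

\begin{lemma}\label{trap}
Let $\tau=(k,j)\in G_\alpha\setminus\{0\}$, and set $u^+=\sup_{m\in\Z}\tau^mu$ and $u^-=\inf_{m\in\Z}\tau^mu$. If $u^+-u^-$ is integrable on $\{0\le k\cdot x<|k|^2\}$, then $u$ and $\tau u$ are comparable.
\end{lemma}

\begin{proof}
The function $\varphi=u-\tau u$ is dominated by $u^+-u^-$, which is bounded and $k$-periodic. Let $a_m$ be the integral of $\varphi^2$ over $\{|k\cdot(x-mk)|<3|k|\}$. The sequence $a_m$ is bounded. We apply Lemma \ref{cost} with cutoffs whose extent in the directions orthogonal to $k$ tends to infinity. The lateral contribution tends to zero. So any improvement $\Delta$ of $u\vee\tau u$ in a bounded part of $\{m|k|^2<k\cdot x<m'|k|^2\}$ satisfies
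\begin{equation}\label{slab}
\Delta\le C(a_m+a_{m'}).
\end{equation}

Let $h$ be a limit of $\tau^mu$ along a sequence $m\to+\infty$. If $h-\tau h$ changed sign, Lemma \ref{gain} would give a fixed improvement in each of infinitely many disjoint balls, contradicting \eqref{slab}. So $\tau^ih$ is monotone in $i$ and converges to a $\tau$-invariant function. This function is also a limit of $\tau^mu$ along some sequence $m\to+\infty$, and along that sequence $a_m\to0$ by dominated convergence. The same holds at $-\infty$. By \eqref{slab}, $u\vee\tau u$ admits no positive improvement, and by Lemma \ref{gain}, $\varphi$ does not change sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rankone}]
Proposition \ref{nonres} handles all translations outside $G_\alpha$. Suppose that $G_\alpha=\Z\tau$ with $\tau\ne0$. By the same proposition, the region $\{u^-(x)<z<u^+(x)\}$ is disjoint from its images under the translations outside $G_\alpha$. Its part above $\{0\le k\cdot x<|k|^2\}$ therefore projects injectively to $\R^{n+1}/\Z^{n+1}$, and has volume at most one. So Lemma \ref{trap} applies.
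\end{proof}

It remains to consider $n=r(\alpha)=2$. Let $P$ be a matrix whose columns form a basis of $\{k\in\Z^2:\alpha\cdot k\in\Z\}$. The function $u(Px)-\alpha\cdot Px$ is bounded, and it is minimal for
\[
F(Px,\ z+\alpha\cdot Px,\ P^{-T}p+\alpha),
\]
which again satisfies our hypotheses. Its translations $T_k$ correspond to the elements of $G_\alpha$. \emph{We therefore assume from now on that $n=2$ and that $u$ is bounded. We must show that $u$ is comparable with every $T_ku$.}

\section{Structure of periodic almost minimizers}

Let $Q=[0,1]^2$, let $e_0$ be the minimum of $E(\cdot,Q)$ over $\Z^2$-periodic functions, and let $M$ be the set of minimizers. This set is nonempty, strictly ordered, invariant under the addition of integers, and compact modulo integers \cite{Mo}. Let $f$ be periodic under a sublattice with fundamental domain $P$. Sorting its translates gives $|P|$ functions which are $\Z^2$-periodic, so by \eqref{sort},
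\begin{equation}\label{torus}
E(f,P)\ge e_0|P| .
\end{equation}

A \emph{gap} is a pair $g=(v_-,v_+)$ of elements $v_-<v_+$ of $M$ with no element of $M$ strictly between them. We set
\[
\theta_g(x,z)=0\vee\Big(\frac{z-v_-(x)}{v_+(x)-v_-(x)}\wedge1\Big).
\]

\begin{lemma}\label{D0}
There is a Borel function $D_0(x,z,p)\in[0,1]$, periodic in $x$, such that the following holds for $K$-Lipschitz functions $f$, with constants depending on $K$.
\begin{itemize}
\item[(a)] If $f\in C^1$, then $|f(x+k)-f(x)|^2\le C_k\int_0^1D_0[f](x+tk)\,dt$ for all $k\in\Z^2$.
\item[(b)] If $f$ is periodic under a sublattice with fundamental domain $P$, then
\[
\int_PD_0[f]\le C\big(E(f,P)-e_0|P|\big),
\]
and for every gap $g$,
\[
\big|P\cap\{\tfrac18\le\theta_g[f]\le\tfrac78\}\big|\le C_g\big(E(f,P)-e_0|P|\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
\noindent[{\bf Step 1}. A foliation near $M$] At $v\in M$, the second variation is given by a nonnegative operator $L_v$ on the torus. Its kernel is trivial or spanned by a positive function, so $L_v$ is positive definite on functions of mean zero. By the implicit function theorem in H\"older spaces, for $s$ near $\int_Qv$ there is a unique $w_s$ near $v$ which is critical for $E(\cdot,Q)$ under the constraint $\int_Qw_s=s$. It depends smoothly on $s$.

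At $v$, the function $\partial_sw_s$ has mean one and $L_v\partial_sw_s$ is constant. It is therefore a multiple of the positive element of the kernel or, if the kernel is trivial, of $L_v^{-1}1>0$. In both cases $\partial_sw_s>0$.

The mean is a homeomorphism from $M$ onto a closed periodic set $\Sigma\subset\R$. By compactness and local uniqueness, the curves $w_s$ fit together on an $\e_0$-neighborhood of $\Sigma$, with $\partial_sw_s\ge c$. Let $I_\e$ be the union of the $\e$-neighborhood of $\Sigma$ and of those complementary intervals of $\Sigma$ which are shorter than $\e_0$. Modulo integers, $I_\e$ has finitely many components, separated by gaps. So for small $\e$ the graphs of the $w_s$, $s\in I_{2\e}$, are disjoint. They foliate an open set $U$, on which $s=\lambda(x,z)$ is smooth with bounded derivatives.

Let $U'\subset U$ correspond to $I_\e$. It contains a uniform neighborhood of the graphs of $M$, and lies at positive distance from the complement of $U$. We define
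\[
D_0=1\wedge|\nabla_x\lambda+\lambda_zp|^2\ \text{ if }(x,z)\in U',\qquad D_0=1\ \text{ otherwise}.
\]

\noindent[{\bf Step 2}. Proof of (a)] Consider the graph of $f$ over $[x,x+k]$. If it is not contained in $U$, it spends a definite time outside $U'$, and (a) follows from the Lipschitz bound. Otherwise, as the $w_s$ are periodic,
\[
|f(x+k)-f(x)|\le C\big|\lambda[f](x+k)-\lambda[f](x)\big|\le C_k\int_0^1D_0[f]^{1/2}(x+tk)\,dt .
\]

\noindent[{\bf Step 3}. Proof of (b)] By sorting, we may assume that $P=Q$. Both inequalities are trivial unless $E(f,Q)-e_0$ is small. In that case $f$ is uniformly close to an element of $M$, by compactness. So the set in the second inequality is empty, and the graph of $f$ lies in $U'$. With $s=\int_Qf$, we claim that
\begin{equation}\label{coer}
E(f,Q)-E(w_s,Q)\ge c\|f-w_s\|_{H^1}^2 .
\end{equation}
This gives the first inequality, because $E(w_s,Q)\ge e_0$ and $\lambda[w_s]$ is constant.

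If \eqref{coer} fails, there are $f_i\to v\in M$, uniformly, for which the left-hand side is at most $o(\|\zeta_i\|_{H^1}^2)$, where $\zeta_i=f_i-w_{s_i}\neq0$. Since $\zeta_i$ has mean zero, the left-hand side equals $\frac12\int_QH_i(\zeta_i,\nabla\zeta_i)$, where the quadratic form $H_i$ is an average of Hessians of $F$. Ellipticity gives $\|\zeta_i\|_{H^1}\le C\|\zeta_i\|_{L^2}\to0$. So $H_i$ converges, boundedly and in measure, to the Hessian along $v$. Moreover a subsequence of $\zeta_i/\|\zeta_i\|_{H^1}$ has a nonzero weak limit $\zeta$ of mean zero. Lower semicontinuity gives $\langle L_v\zeta,\zeta\rangle\le0$, a contradiction.
\end{proof}

We turn to transitions on a cylinder, which will serve as our one-dimensional problem. Fix a gap $g=(v_-,v_+)$, an element $\bar v\ge v_+$ of $M$, and a primitive vector $k\in\Z^2$. On $\mathcal C=\R^2/\Z k$ we use the height $y=k^\perp\cdot x$, where $\perp$ is the rotation by $\pi/2$. Each \emph{row} $\{i\le y\le i+1\}$, $i\in\Z$, is a fundamental domain of $\Z^2$.

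Let $\T$ be the set of $w\in H^1_{\rm loc}(\mathcal C)$ which equal $v_-$ near $y=-\infty$ and $\bar v$ near $y=+\infty$. We put
\[
J(w)=E(w,\{|y|<m\})-2me_0\quad(m\in\mathbb N\text{ large}),\qquad\sigma=\inf_\T J .
\]
If we follow $w$ by a fixed transition from $\bar v$ back to $v_-$, we obtain a function on a large torus for which
\begin{equation}\label{close}
E-e_0|P|=J(w)+C .
\end{equation}
So $\sigma$ is finite by \eqref{torus}. By \eqref{sort} and \eqref{torus}, truncation between $v_-$ and $\bar v$ does not increase $J$. Solving the Dirichlet problem on long bands, we thus find a minimizing sequence which lies between $v_-$ and $\bar v$ and has a uniform Lipschitz bound $K_0$. For $K\ge K_0$, let $\T_K$ be the set of $K$-Lipschitz $w\in\T$ with $v_-\le w\le\bar v$.

\begin{lemma}\label{D1}
For $K\ge K_0$ there is a continuous function $D_1(x,z,p)\ge0$, periodic in $x$ and vanishing unless $\frac14<\theta_g<\frac34$, with the following properties.
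\begin{itemize}
\item[(a)] For every $\delta>0$ there is $C_\delta$ such that
\[
\int_{\mathcal C}D_1[w]\le\delta+C_\delta\big(J(w)-\sigma\big)\quad\text{for all }w\in\T_K .
\]
\item[(b)] If $h$ is a bounded minimal solution and $D_1[h]$ vanishes near a point where $\theta_g[h]=\frac12$, then $T_kh=h$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\HH$ be the set of locally uniform limits of sequences $w_i\in\T_K$ with $J(w_i)\to\sigma$. It is closed and invariant under $\Z^2$.

Let $w_i\to w$ be such a sequence, let $B$ be a bounded band, and let $\zeta\in H^1_0(B)$. We replace $w_i$ by $w+\zeta$ in $B$, and interpolate in two adjacent layers whose width tends to zero slowly. The gradients stay bounded in these layers, so
\[
\limsup E(w_i,B)\le E(w+\zeta,B).
\]
Taking $\zeta=0$ and using uniform convexity in $p$, we see that $w_i\to w$ strongly in $H^1_{\rm loc}$. Taking general $\zeta$, we see that $w$ minimizes $E$ on bands, and so is a smooth solution.

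By \eqref{sort}, the maximum of two minimizing sequences is a minimizing sequence. So $\HH$ is stable under $\vee$, and by the strong maximum principle it is totally ordered. Harnack's inequality gives
\begin{equation}\label{lip}
|\nabla(w-w')|\le C|w-w'|\quad\text{for }w,w'\in\HH .
\end{equation}
We define
\[
D_1(x,z,p)=\big(\tfrac14-|\theta_g(x,z)-\tfrac12|\big)_+\ \min_{w\in\HH}\big(|z-w(x)|+|p-\nabla w(x)|\big).
\]

Let $w\in\T_K$. By \eqref{close}, Lemma \ref{D0}(b) and the Lipschitz bound, $D_1[w]$ vanishes outside at most $C(1+J(w)-\sigma)$ rows. As $D_1[w]$ is bounded, this proves (a) when $J(w)-\sigma$ is bounded away from zero. If (a) failed, there would therefore be a minimizing sequence with $\int D_1[w_i]\ge\delta/C$ on some row. After translations, this contradicts strong convergence to an element of $\HH$.

In case (b), let $x_0$ be the given point. At each $x$ near $x_0$, some element of $\HH$ has the same value and gradient as $h$. Let $w$ be this element at $x_0$. By \eqref{lip}, $|\nabla(h-w)|\le C|h-w|$ near $x_0$, so $h=w$ there. By unique continuation $h\equiv w$, which is $k$-periodic.
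\end{proof}

\section{Upper bound and limits at infinity}

We start with the crude estimate which selects good circles.

\begin{pro}\label{crude}
For $R\ge1$, $k\in\Z^2$ and every gap $g$,
\[
\int_{B_R}|T_ku-u|^2\le C_kR,\qquad\big|B_R\cap\{\tfrac18\le\theta_g[u]\le\tfrac78\}\big|\le C_gR .
\]
Moreover, every $\Z^2$-periodic minimal solution belongs to $M$.
\end{pro}

\begin{proof}
Let $P=[-N,N]^2$. Interpolating between $u$ and some $v\in M$ in a unit layer along $\partial P$ gives $E(u,P)\le e_0|P|+CN$. For a periodic minimal solution, this proves the last assertion. Next, modify $u$ in the same layer so that it equals $v$ on $\partial P$, and extend it periodically. The resulting function obeys the same energy bound, and Lemma \ref{D0} gives the two estimates.
\end{proof}

The next lemma is part of Bangert's classification \cite{B89}; see also \cite{JG}. We give a proof by pulling two transitions apart, in the spirit of \cite{BSS}.

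\begin{lemma}\label{front}
Let $h$ be a bounded minimal solution which is comparable with every $T_kh$. Then either $h\in M$, or there are a gap $g=(v_-,v_+)$ and a unit vector $\nu=\nu(h)$ such that
\[
T_kh>h\ \text{ if }k\cdot\nu>0,\qquad h-v_\pm\to0\ \text{ uniformly as }\nu\cdot x\to\pm\infty .
\]
In the second case $v_-<h<v_+$, and we call $h$ a \emph{front} of $g$.
\end{lemma}

\begin{proof}
Assume that $h\notin M$, so that $h$ is not periodic. The set $\Pi=\{k:T_kh>h\}$ is nonempty, stable under addition, and does not contain $0$. So $0$ is not in its convex hull, and there is a unit vector $\nu$ with $k\cdot\nu\ge0$ on $\Pi$.

Let $k\cdot\nu>0$. Then $-k\notin\Pi$, so $T_kh\ge h$. Equality would give $k'-mk\in\Pi$ for all $k'\in\Pi$ and $m\in\mathbb N$, which is impossible. Hence $T_kh>h$. For every $k'$ there is $m_0$ with $T_{-m_0k}h<T_{k'}h<T_{m_0k}h$. It follows that the monotone limits $v_\pm=\lim_{m\to\pm\infty}T_{mk}h$ are periodic, hence in $M$, and that $h-v_\pm\to0$ uniformly as $\nu\cdot x\to\pm\infty$. The gradients converge as well.

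Suppose that $v_-<v<v_+$ for some $v\in M$. There is $\rho$ such that every disc $B_\rho(x)$ with $\nu\cdot x=0$ contains a unit disc where $h-v\ge c$ and one where $h-v\le-c$. By Lemma \ref{gain}, $h\wedge v$ can be improved by a fixed amount in each $B_{9\rho}(x)$.

Take a basis $(k,k')$ of $\Z^2$ with $k\cdot\nu>0$. Take $m$ so large that $h_1=T_{-mk}h<v$ on $\{\nu\cdot x\le9\rho\}$. The function $\tilde h=(h\wedge v)\vee h_1$ equals $h\wedge v$ there, and
\[
F[\tilde h]-F[h]=F[T_{-mk}(h\vee v)]-F[h\vee v]\quad\text{a.e.}
\]
Let $\Omega$ be a union of $N$ adjacent columns in the direction $k$, each made of $2L+1$ cells of this basis, with its middle cell meeting $\{\nu\cdot x=0\}$. The integral of the right-hand side over a column telescopes to $m$ cells at each end. In these cells the energy is $e_0+\e_L$, where $\e_L$ denotes a quantity tending to zero as $L\to\infty$. Hence
\[
E(\tilde h,\Omega)\le E(h,\Omega)+\e_LN .
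\]
Along the top and bottom of $\Omega$, $\tilde h-h$ is small in $C^1$. So gluing $\tilde h$ to $h$ along $\partial\Omega$ costs at most $\e_LN+CL$. On the other hand, $\tilde h$ can be improved by $cN$ in $\Omega$. Taking first $L$ and then $N$ large contradicts the minimality of $h$. So $(v_-,v_+)$ is a gap.
\end{proof}

Let $\A$ be the set of limits of $T_ju$ along sequences $|j|\to\infty$. It is compact in $C^\infty_{\rm loc}$ and invariant under $\Z^2$.

\begin{lemma}\label{limits}
Every element of $\A$ belongs to $M$ or is a front. Moreover, fix a gap $g$ and $s\in(0,\frac12)$, and consider the pairs $(h,x)\in\A\times\R^2$ with $s\le\theta_g[h](x)\le1-s$. For these pairs:
\begin{itemize}
\item $h$ is a front of $g$, and $\nu(h)$ depends continuously on $h$;
\item $h-v_\pm$ and its gradient tend to zero at $x'$ as $\nu(h)\cdot(x'-x)\to\pm\infty$, uniformly in $(h,x)$.
\end{itemize}
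\end{lemma}

\begin{proof}
By Proposition \ref{crude}, there are annuli of width $3$ and arbitrarily large radius on which $\int|T_ku-u|^2\le C$. By Lemma \ref{cost}, all improvements of $u\vee T_ku$ are therefore bounded by one constant. If $T_kh-h$ changed sign for some $h\in\A$, Lemma \ref{gain} would give a fixed improvement in infinitely many disjoint discs. So Lemma \ref{front} applies to every $h\in\A$.

The pairs in the statement form a compact set modulo $\Z^2$. Each such $h$ is a front of $g$, because its graph enters this gap. If $h_i\to h$ and $\nu(h_i)\to\nu'$, then $T_kh\ge h$ whenever $k\cdot\nu'>0$, so $\nu'=\nu(h)$.

Given $\delta>0$ and $h$, choose $j$ with $T_jh>v_+-\delta$ on $Q$. The same inequality holds for all $h'$ near $h$. It then holds with $j$ replaced by any $j'$ such that $(j'-j)\cdot\nu(h')>0$. By compactness, the convergence to $v_+$ is uniform. The case of $v_-$ is symmetric, and the gradients converge by interpolation.
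\end{proof}

We now describe the interfaces of $u$. For each $x$ we choose $h_x\in\A$, depending only on the lattice cell of $x$, so that for every $L$,
\begin{equation}\label{hx}
\|u-h_x\|_{C^1(B_L(x))}\to0\quad\text{as }|x|\to\infty .
\end{equation}
A statement holds for \emph{far} points if it holds outside a disc whose radius depends on the parameters already chosen.

Fix a gap $g$. Let $\chi[f]$ be the convolution of $\theta_g[f]$ with a standard radial mollifier of large radius $r$. If $h\in\A$ and $\frac13\le\chi[h](x)\le\frac23$, then $\theta_g[h]$ takes a value in $[\frac14,\frac34]$ within distance $r$ of $x$. By Lemma \ref{limits}, $\theta_g[h]$ then differs from the indicator of a half-plane with inner normal $\nu(h)$ by $o(r^2)$ in $L^1(B_r(x))$, uniformly as $r\to\infty$. We can therefore fix $r$ such that, at all these points,
\[
\nabla\chi[h]\cdot\nu(h)\ge c+|\nabla\chi[h]\cdot\nu(h)^\perp| .
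\]
Choose a regular value $t_0\in(\frac13,\frac23)$ of $\chi[u]$, and let
\[
\Gamma=\Gamma_g=\{\chi[u]=t_0\}.
\]
This is a properly embedded smooth curve, possibly empty or disconnected. We call $\{\chi[u]>t_0\}$ its \emph{high} side. For far $x\in\Gamma$ we put $\nu(x)=\nu(h_x)$, and at the other points of $\Gamma$ we let $\nu(x)$ be any fixed unit vector. From \eqref{hx} and Lemma \ref{limits} we get a constant $C_0$ with the following property.
\begin{equation}\label{flat}
\parbox{0.86\textwidth}{For every $L$ and all far $x\in\Gamma$, in the square of side $2L$ centered at $x$ and aligned with $\nu(x)$, the set $\Gamma$ is a single graph of slope at most $2$ over the line $x+\R\nu(x)^\perp$. It stays within distance $C_0$ of this line, and $\nu(x)$ points to its high side.}
\end{equation}
Within bounded distance of each point of $\Gamma$ there is a disc of fixed radius on which $\frac18\le\theta_g[u]\le\frac78$. So Proposition \ref{crude} and \eqref{flat} give
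\begin{equation}\label{length}
\operatorname{length}(\Gamma\cap B_R)\le CR\quad\text{for }R\ge1 .
\end{equation}

\section{Lower bound and direction of the interfaces}

We keep the gap $g$ fixed. Given a primitive $k\in\Z^2$, we call a bounded domain $\Omega$ \emph{admissible} if:
\begin{itemize}
\item $\partial\Omega$ is a closed component of $\Gamma$, or a Jordan curve made of at most four pieces, each a segment or an arc of $\Gamma$;
\item $\Omega$ lies on the high side of all these arcs, or on the low side of all of them;
\item $\Omega$ lies in an open half-plane $H$ whose boundary is parallel to $k$.
\end{itemize}
We denote by $\ell$ the length of $\partial\Omega$, and by $\ell_0$ the total length of the segments not contained in $\partial H$.

\begin{pro}\label{cut}
For $\eta,\delta>0$ there is $C$ with the following property. For every admissible $\Omega$, the points of the arcs of $\partial\Omega$ where $|k\cdot\nu|\ge\eta$ have total length at most $\delta\ell+C(1+\ell_0)$.
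\end{pro}

\begin{proof}
Replacing $u$ by $-u$ and $F$ by $F(x,-z,-p)$ if necessary, we assume that $\Omega$ is on the high side. Replacing $k$ by $-k$ if necessary, we assume that $H=\{y<y_0\}$. Fix $\bar v\in M$ with $\bar v>u$ and $\bar v\ge v_+$.

\medskip
\noindent[{\bf Step 1}. The competitor] Let $\e>0$. Choose $b\in\T_{K_0}$ with $J(b)\le\sigma+\e$. After a translation, $b=v_-$ on $H$ and $b=\bar v$ on $\{y\ge y_0+m\}$, where $m$ depends only on $\e$. For a large integer $L$ and for $L\le i<2L$, let
\[
\xi=1\wedge\big(i+1-\dist(\cdot,\Omega)\big)_+,\qquad\tilde u=u-\xi(u-b)_+,\qquad f=b+\xi(u-b)_+ .
\]
Then $v_-\le f\le\bar v$, and $f$ has a Lipschitz bound $K\ge K_0$ independent of $\e$, $L$ and $\Omega$. We claim that $L=L(\e)$ and $i$ can be chosen so that, on any disc containing the support of $\xi$,
\begin{equation}\label{up}
E(f)-E(b)\le\e\ell+C_\e(1+\ell_0).
\end{equation}

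The function $F[\tilde u]+F[f]-F[u]-F[b]$ vanishes a.e.\ outside $\{u>b\}\cap\{0<\xi<1\}$. On this set it is bounded by $C|X|$, where $X=(u-b,\nabla(u-b))$. We use $E(\tilde u)\ge E(u)$ and average over $i$. For some $i$ this gives
\begin{equation}\label{avg}
E(f)-E(b)\le\frac CL\int_A|X|,\qquad A=\{u>b\}\cap\{L<\dist(\cdot,\Omega)<2L\}.
\end{equation}
Here $X$ is bounded and $|A|\le CL(\ell+L)$. Since $u<\bar v$, the set $A\setminus H$ lies in $\{y_0\le y\le y_0+m\}$, and so has area at most $m(\ell+4L)$.

Now let $x'\in A\cap H$, and let $x\in\partial\Omega$ be a nearest point to $x'$. The segment $(x,x']$ lies outside $\overline\Omega$, so $x$ is not an interior point of a piece contained in $\partial H$. We discard those $x'$ for which $x$ lies on another segment, or within $20L$ of an endpoint of a piece, or is not far. They cover an area at most $C_L(1+\ell_0)$.

For the remaining $x'$, the graph given by \eqref{flat} in the square of side $20L$ around $x$ is part of $\partial\Omega$. The point $x'$ is on its low side, at distance more than $L$ from it. Hence $\nu(x)\cdot(x'-x)\le C_0-L$. By Lemma \ref{limits} and \eqref{hx}, $|X(x')|\le\e_L$, where $\e_L\to0$ as $L\to\infty$.

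The right-hand side of \eqref{avg} is therefore at most $C(m/L+\e_L)\ell+C_{m,L}(1+\ell_0)$. This proves \eqref{up} for all large $L$.

\medskip
\noindent[{\bf Step 2}. Slicing] The support of $f-b$ has diameter at most $\ell+4L$. So we may view $f$ as a function on $\R^2/\Z Nk$, for an integer $N\le\ell+4L+2$. Sorting the translates $T_{jk}f$, $0\le j<N$, gives $w_1,\dots,w_N\in\T_K$. By \eqref{sort} and \eqref{up},
\[
\sum_j\big(J(w_j)-\sigma\big)=N\big(J(b)-\sigma\big)+E(f)-E(b)\le2\e\ell+C_\e(1+\ell_0).
\]
Let $\delta'>0$ and take $\e=\delta'/C_{\delta'}$, with $C_{\delta'}$ from Lemma \ref{D1}(a). That lemma and \eqref{sort} give
\[
\int D_1[f]=\sum_j\int_{\mathcal C}D_1[w_j]\le3\delta'\ell+C(1+\ell_0).
\]
On $\Omega'=H\cap\{\dist(\cdot,\Omega)<L\}$ we have $f=u\vee v_-$, so $D_1[f]=D_1[u]$ there. Thus
\begin{equation}\label{low}
\int_{\Omega'}D_1[u]\le3\delta'\ell+C(1+\ell_0).
\end{equation}

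\noindent[{\bf Step 3}. Conclusion] A front $h$ with $k\cdot\nu(h)\ne0$ is not $k$-periodic. By Lemma \ref{D1}(b), Lemma \ref{limits} and compactness, there are $\rho,c>0$, independent of $\delta'$, such that
\[
\int_{B_\rho(x)}D_1[u]\ge c\quad\text{for all far }x\in\Gamma\text{ with }|k\cdot\nu(x)|\ge\eta .
\]
We may assume that $L>\rho$. Consider the points $x$ of this kind on the arcs of $\partial\Omega$.

If $\dist(x,\partial H)>\rho$, then $B_\rho(x)\subset\Omega'$. By \eqref{flat} and Fubini's theorem, these points have length at most $C'\int_{\Omega'}D_1[u]$, with $C'$ independent of $\delta'$.

If $\dist(x,\partial H)\le\rho$, then by \eqref{flat} the curve $\Gamma$ leaves $\overline H$ within bounded distance of $x$. So $x$ is within bounded distance of an endpoint of its arc.

The points of the second type, and those which are not far, have bounded total length. The result follows from \eqref{low} with $\delta'=\delta/(3C')$.
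\end{proof}

Proposition \ref{cut} plays the role of the strict convexity of the surface tension, which is proved for periodic perimeters in \cite{CGN}. It forces the interface to have a single direction.

\begin{pro}\label{direction}
Assume that $\Gamma_g$ is unbounded. Every sequence $R_i\to\infty$ has a subsequence along which, for some unit vector $\nu_g$:
\begin{itemize}
\item[(a)] for each $\e>0$, the set $\{x\in\Gamma_g\cap B_{R_i}:|\nu(x)-\nu_g|>\e\}$ has length $o(R_i)$;
\item[(b)] $\theta_g[u](R_i\,\cdot)$ converges a.e.\ in $B_1$ to the indicator of $\{\nu_g\cdot x>0\}$.
\end{itemize}
\end{pro}

\begin{proof}
\noindent[{\bf Step 1}. Components] Every unit vector satisfies $|k\cdot\nu|\ge\frac12$ for $k=(1,0)$ or for $k=(0,1)$. We apply Proposition \ref{cut} with these two vectors, and with half-planes containing $\overline\Omega$. This gives
\begin{equation}\label{iso}
\ell\le C(1+\ell_0)
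\end{equation}
for every domain satisfying the first two conditions of admissibility, where $\ell_0$ now counts all the segments.

In particular the closed components of $\Gamma$ have bounded length. By \eqref{flat} they lie in a bounded set, so there are finitely many of them. By \eqref{length} there are also finitely many unbounded components.

Let $\gamma$ be an unbounded component, parametrized by arclength, and write $\nu(t)=\nu(\gamma(t))$. By \eqref{flat} we can orient $\gamma$ so that, for every $L$ and all large $|t|$,
\begin{equation}\label{move}
\gamma(s')-\gamma(s)=\lambda\,(s'-s)\,\nu(t)^\perp+O(1)\quad\text{for }t-L\le s<s'\le t+L .
\end{equation}
Here $\lambda=\lambda(t,s,s')\in[\frac13,1]$, and the $O(1)$ does not depend on $L$.

\medskip
\noindent[{\bf Step 2}. No backtracking] Fix a primitive $k$ and $\eta,\delta>0$. We claim that on every interval $[a,a']$, one of the sets $\{k\cdot\nu(t)\ge\eta\}$ and $\{k\cdot\nu(t)\le-\eta\}$ has measure at most $4\delta(a'-a)+C$.

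Let $y(t)=k^\perp\cdot\gamma(t)$, and suppose for instance that $y(a)\le y(a')$. The function
\[
\tilde y(t)=y(a')\wedge\max_{[a,t]}y
\]
is nondecreasing, agrees with $y$ at $a$ and $a'$, and is locally constant outside $Z=\{y=\tilde y\}$. On each component of $[a,a']\setminus Z$, the curve $\gamma$ and its chord therefore bound an admissible domain with $\ell_0=0$. By Proposition \ref{cut} there is $L_0$ such that, in each component longer than $L_0$, the set $\{|k\cdot\nu|\ge\eta\}$ has relative measure at most $3\delta$.

It remains to estimate the set $Z'$ of those $t$ with $k\cdot\nu(t)\le-\eta$ and $\dist(t,Z)\le L_0$. Let $t\in Z'$ with $|t|$ large. Since $y$ is nondecreasing on $Z$, \eqref{move} shows that $Z\cap[t-L,t+L]$ has diameter at most $C/\eta$. So $Z'$ meets $[t-L+L_0,t+L-L_0]$ in a set of measure at most $2L_0+C/\eta$. For large $L$ this gives $|Z'|\le\delta(a'-a)+C$, and the claim follows.

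\medskip
\noindent[{\bf Step 3}. Each component is straight] Let $t_i\to\infty$. Along a subsequence, the distribution of $\nu(t)$ over $[-t_i,t_i]$ converges to a probability measure on the circle. By Step 2, for each $k$ this measure vanishes on one of the two open half-circles $\{\pm k\cdot\nu>0\}$. Any two distinct unit vectors are separated in this way by some $k$. So the measure is a Dirac mass, say at $\nu_\gamma$.

By \eqref{move}, a subsequence of $\gamma(t_i\,\cdot)/t_i$ converges uniformly on $[-1,1]$ to a path through the origin with velocity $\lambda(t)\nu_\gamma^\perp$, where $\lambda\ge\frac13$. As the sequence $t_i$ was arbitrary, $|\gamma(t)|\ge|t|/4$ for large $|t|$.

We now take $t_i=4R_i$. Then $\gamma\cap B_{R_i}\subset\gamma([-t_i,t_i])$, assertion (a) holds for $\gamma$, and the rescaled curve converges in $B_1$ to a diameter.

\medskip
\noindent[{\bf Step 4}. Uniqueness of the unbounded component] Suppose there are several. Then two of them, $\gamma_1$ and $\gamma_2$, can be joined by a path whose interior avoids $\Gamma$. So their sides facing each other are both high or both low. As the curves are disjoint, they converge to the same diameter, with direction $e$ say.

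Near each of the points $\pm R_ie/2$, we join $\gamma_1$ to $\gamma_2$ by a segment of length $o(R_i)$ whose interior avoids both curves. These segments and the arcs between them bound a domain with $\ell\ge R_i$ and $\ell_0=o(R_i)$. This contradicts \eqref{iso}.

So there is a single unbounded component $\gamma$, and (a) holds with $\nu_g=\nu_\gamma$. The rescaled high side converges in $B_1$ to $\{\nu_g\cdot x>0\}$. By Lemma \ref{limits} and \eqref{hx}, at far points which are also far from $\Gamma$, the function $\theta_g[u]$ is close to $1$ on the high side and close to $0$ on the low side. This proves (b).
\end{proof}

\section{Proof of Theorem~\ref{main}}

Recall that $u$ is bounded, and that we must compare it with each $T_ku$. We first assume that $\A$ contains a front, so that some $\Gamma_g$ is unbounded.

There are at most countably many gaps. By a diagonal argument, one sequence $R_i\to\infty$ satisfies the conclusions of Proposition \ref{direction} for every $g$ with $\Gamma_g$ unbounded. If $g'$ lies above $g$, then $\theta_{g'}\le\theta_g$. So by part (b), all the vectors $\nu_g$ equal a single vector $\nu_\infty$.

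Let $k\cdot\nu_\infty>0$ and $\varphi=u-T_ku$. Given $\eta>0$, we call a lattice cell \emph{bad} if $\varphi>\eta$ somewhere in it. We claim that
\begin{equation}\label{bad}
B_{R_i/2}\text{ meets only }o(R_i)\text{ bad cells}.
\end{equation}

Let $x$ be a far point with $\varphi(x)>\eta$, and let $h=h_x$. Then $h(x)-h(x+k)>\eta/2$. So $h$ is a front with $k\cdot\nu(h)\le0$, in a gap $g$ with $\max(v_+-v_-)\ge\eta/2$. Only finitely many such gaps lie between the bounds of $u$.

Since $\theta_g[h](x)-\theta_g[h](x+k)\ge c\eta$, the function $\theta_g[h]$ takes a value in $[s,1-s]$ on $[x,x+k]$, where $s=s(\eta)>0$. By Lemma \ref{limits} and \eqref{hx}, within bounded distance of $x$ there is an arc of $\Gamma_g$ of unit length on which $k\cdot\nu\le\frac12k\cdot\nu_\infty$. Now \eqref{bad} follows from Proposition \ref{direction}(a).

Suppose that $\varphi$ changes sign. By Lemma \ref{gain}, $u\vee T_ku$ can be improved by some $\Delta>0$ in a fixed disc. Let $L\ge1$, and cut $B_{R_i/2}\setminus B_{R_i/4}$ into concentric annuli of width $L+2$. By \eqref{bad}, for large $i$ at least half of them meet no bad cell. By Proposition \ref{crude}, one of these annuli, $S$, satisfies
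\[
\sup_S\varphi\le\eta,\qquad\int_S\varphi^2\le CL,
\]
with $C$ independent of $\eta$ and $L$. We apply Lemma \ref{cost} with a radial cutoff of slope $1/L$ and obtain
\[
\Delta\le\frac CL+C\eta^{1/2}L .
\]
Choosing first $L$ large and then $\eta$ small gives a contradiction.

So $\varphi$ does not change sign. Since $\A$ contains fronts $h$ with $\nu(h)$ close to $\nu_\infty$, and these satisfy $T_kh>h$, we conclude that
\begin{equation}\label{mono}
T_ku\ge u\quad\text{whenever }k\cdot\nu_\infty>0 .
\end{equation}
This gives comparability for every $k$ with $k\cdot\nu_\infty\ne0$.

Suppose now that $k\cdot\nu_\infty=0$, with $k$ primitive. Complete $k$ to a basis $(k,k')$ of $\Z^2$ with $k'\cdot\nu_\infty>0$. Let $u^+$ and $u^-$ be the supremum and infimum of the translates $T_{mk}u$. By \eqref{mono}, $T_{k'}u^-\ge u^+$, so
\[
\sum_{j\in\Z}(u^+-u^-)(x+jk')\le\sup u-\inf u .
\]
Thus $u^+-u^-$ is integrable on $\R^2/\Z k$. By Lemma \ref{trap}, $u$ is comparable with $T_ku$, and hence with every $T_{mk}u$.

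Finally, assume that $\A$ contains no front. Then $T_ku-u\to0$ at infinity, so \eqref{bad} holds for every $k$. The argument with the annuli shows again that $u$ and $T_ku$ are comparable. Together with Section 2, this proves the theorem. \qed

\begin{proof}[Proof of Corollary \ref{AC}]
Change $V$ for $|z|>1$ so that it is smooth, nonnegative and $3$-periodic in $z$. Truncating competitors at $\pm1$ shows that $u$ is still minimal. After rescaling $z$, Theorem \ref{main} applies with $\alpha=0$. The only periodic minimizers with values in $[-1,1]$ are $\pm1$, so the conclusion follows from Lemma \ref{front}.
\end{proof}

\end{document}
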